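\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Hess}{Hess}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{\Large\bf Flatness of manifolds without conjugate points asymptotic to a normed space, and convergence of volumes, via a length--angle estimate}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Burago and Ivanov proved that a periodic Riemannian metric on $\R^n$ without conjugate points is flat. Guillarmou, Mazzucchelli and Tzou proved the same for metrics with a rapidly decaying asymptotic expansion at infinity. In both cases the manifold looks like a normed space from far away.

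We show that a complete simply connected $n$-manifold without conjugate points and with volume growth $O(r^n)$ is isometric to $\R^n$ as soon as one of its asymptotic cones is a normed space. No periodicity, rate of convergence or curvature bound is assumed. The proof involves a length--angle estimate and a descending induction on dyadic scales like those that Liu, Yan and Zhou used in the $N$-body problem. A topological argument replaces their summability condition.

The same method shows that volume is continuous under Gromov--Hausdorff convergence of closed manifolds with injectivity radius bounded below and volume bounded above. This is a curvature-free counterpart of the volume convergence theorem of Colding and Cheeger--Colding.

\medskip\noindent
2020 {\it Mathematics Subject Classification:} 53C24, 53C22, 53C23.

\noindent{\it Key words and phrases:} conjugate points, asymptotic cone, injectivity radius, volume convergence.
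\end{abstract}

\tableofcontents

\section{Introduction}

Let $M$ be a complete connected smooth Riemannian manifold of dimension $n\ge2$. It has \emph{no conjugate points} if no nontrivial Jacobi field along a geodesic vanishes twice. For simply connected $M$ this means that every geodesic is minimizing, that is, $\inj(M)=\infty$. We write $B(x,r)$ for the open metric ball and $\omega_n$ for the volume of the unit ball of $\R^n$.

The rigidity theory of such manifolds began in 1948 with Hopf's theorem on two-dimensional tori \cite{Ho}. Its extension to all dimensions, known as the Hopf conjecture, was obtained by Burago--Ivanov \cite{BI}.

\begin{thm}\label{tBI}
A $\mathbb Z^n$-periodic Riemannian metric on $\R^n$ without conjugate points is flat.
\end{thm}

A second line of work concerns perturbations of the Euclidean metric $g_0$. Compactly supported ones were treated by Green--Gulliver \cite{GG} for $n=2$ and by Croke \cite{Cr91} for all $n$. Guillarmou--Mazzucchelli--Tzou \cite{GMT} proved the following.

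\begin{thm}\label{tGMT}
Let $g$ be a metric on $\R^n$ without conjugate points. Suppose that near infinity $g-g_0=|x|^{-m}a(1/|x|,x/|x|)$, where $m>2$ is an integer and the tensor $a$ is smooth on $[0,1]\times\mathbb S^{n-1}$. Then $g$ is flat.
\end{thm}

By an \emph{asymptotic cone} of $M$ we mean a pointed Gromov--Hausdorff limit of $(M,d/r_i,o)$ for some sequence $r_i\to\infty$. In both theorems the asymptotic cone is a normed space; for periodic metrics see \cite{Bu}. The two proofs, however, use much more. The first averages over the compact quotient, and the second analyses the scattering map term by term at infinity.

This leads to the question whether the shape of the asymptotic cone already forces flatness. For surfaces whose large-scale geometry is approximately Euclidean, Eilat--Klartag \cite{EK} deduced flatness from the area growth theorem of Bangert--Emmerich \cite{BE}. To our knowledge the question has remained open for $n\ge3$, even for metrics bi-Lipschitz to $g_0$. The obstacle is that distances known up to an error $o(r)$ give no evident upper bound for volumes with the sharp constant.

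We answer the question for manifolds with volume growth $O(r^n)$.

\begin{thm}\label{main}
Let $M$ be a complete simply connected Riemannian $n$-manifold without conjugate points such that
\begin{equation}\label{growth}
\liminf_{r\to\infty}r^{-n}\vol B(o,r)<\infty
\end{equation}
for some $o\in M$. If some asymptotic cone of $M$ is isometric to a normed space, then $M$ is isometric to $\R^n$.
\end{thm}

This contains Theorems \ref{tBI} and \ref{tGMT}. Part of the proof parallels the construction of hyperbolic motions by Liu--Yan--Zhou \cite{LYZ}. They observe that a geodesic whose Euclidean length exceeds its displacement $S$ by at most $\Psi$ deviates from its chord by an angle $O(\sqrt{\Psi/S})$. They then carry this information from the largest scale downward through dyadic scales, under a condition that makes the angles summable. We apply such an estimate to the images of geodesics in approximate coordinates. In our setting it holds only on average over the geodesics, and no summability is available. We show instead that a small error at one scale is forced, for a topological reason, to remain small at the next.

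The outcome is a statement about convergence of volumes, which also has a version for closed manifolds. Under a lower Ricci curvature bound, Colding \cite{Co} and Cheeger--Colding \cite{CC} proved that volume is continuous along noncollapsing Gromov--Hausdorff convergent sequences. The closed $n$-manifolds with injectivity radius bounded below and volume bounded above form another classical precompact family \cite{Cr80,Ya}. Their limits are rectifiable by Sormani--Wenger \cite{SW}. The curvature-free results on volume that we know of give only lower semicontinuity; see Ivanov \cite{Iv}. Below, $\cH^n$ is the Hausdorff measure, normalized to agree with Lebesgue measure on $\R^n$.

\begin{thm}\label{closed}
Let $M_i$ be closed connected Riemannian $n$-manifolds with $\inj(M_i)\ge\iota>0$ and $\vol(M_i)\le v<\infty$. Suppose that $M_i$ converges to a compact metric space $X$ in the Gromov--Hausdorff sense. Then we have the following:
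\begin{enumerate}
\item[(i)] The volume measures of $M_i$ converge weakly to $\cH^n$ on $X$. In particular, $\vol(M_i)\to\cH^n(X)$.
\item[(ii)] At $\cH^n$-almost every point, the tangent cone of $X$ is the Euclidean space $\R^n$.
\end{enumerate}
\end{thm}

For metrics on $\R^n$ and for mechanical Hamiltonians, Theorem \ref{main} has the following consequence.

\begin{cor}\label{cor}
Let $g$ be a smooth metric on $\R^n$ with $C^{-1}g_0\le g\le Cg_0$. Suppose that $r_i^{-1}d_g(r_ix,r_iy)\to\|x-y\|$ locally uniformly, for some norm and some sequence $r_i\to\infty$.
\begin{enumerate}
\item[(i)] If $g$ has no conjugate points, then $g$ is flat.
\item[(ii)] Let $g=2(h+U)g_0$ with $h>0$ and $U\ge0$, so that $d_g$ is Ma\~n\'e's potential of the Hamiltonian $\frac12|p|^2-U(x)$ at energy $h$. If every trajectory of energy $h$ minimizes $g$-length, then $U$ is constant.
\end{enumerate}
\end{cor}

The hypotheses hold, for example, when $g$ differs from a periodic metric by a tensor tending to $0$ at infinity, however slowly.

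\begin{rem}
The assumption on the cone cannot be omitted from Theorem \ref{main}: there are nonflat, nonpositively curved, asymptotically conical metrics on $\R^n$, and they satisfy \eqref{growth}. We do not know whether \eqref{growth} can be omitted.
\end{rem}

Several other ideas are borrowed. The combination of John's ellipsoid with averaging over the Liouville measure in Section 4 is due to Burago--Ivanov \cite{BI}. The trace map in Section 5 is a weighted form of the transfer for ramified coverings \cite{Sm}. The selection of good points by a maximal function in Section 6 is familiar from Cheeger--Colding theory. The use of Santal\'o's formula in the Appendix goes back to Croke \cite{Cr80}.

Section 2 outlines the argument, and Sections 3--8 give the proofs.

\section{Sketch of the proof of Theorem \ref{main}}

We first fix notation. Let $SM$ be the unit tangent bundle, $SA$ its part over $A\subset M$, $\varphi_t$ the geodesic flow, and $\gamma_v$ the geodesic with initial velocity $v$. The Liouville measure $\lambda$ is normalized so that each fibre $S_xM$ has mass one. It is invariant under $\varphi_t$, and $\lambda(SA)=\vol A$. Functions on $M$ are also regarded as functions on $SM$.

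If $F:M\to\R^k$ is Lipschitz, then $dF$ is a bounded function defined almost everywhere on $SM$. By invariance of $\lambda$, for almost every $v$ we have $(F\circ\gamma_v)'(t)=dF(\varphi_tv)$ for almost every $t$. The \emph{distortion} of $F$ on $B(x,r)$ is
\[
D(x,r)=\frac1r\sup_{y,y'\in B(x,r)}\big|d(y,y')-|F(y)-F(y')|\big|.
\]
For a map $F_i$ we write $D_i$.

A sequence of complete connected Riemannian $n$-manifolds $M_i$ is \emph{admissible} if there are $K<\infty$ and $R_i\to\infty$ such that
\begin{equation}\label{adm}
\inj(M_i)>2R_i\quad\text{and}\quad\vol B(x,R_i)\le KR_i^n\quad\text{for all }x\in M_i.
\end{equation}
Admissibility is preserved when the metrics are multiplied by constants larger than $1$. Both main theorems will follow from the next one.

\begin{thm}\label{local}
Let $M_i$ be admissible, and suppose that $(M_i,o_i)$ converges in the pointed Gromov--Hausdorff sense to a normed space $(V,0)$. Then $V$ is isometric to $\R^n$, and
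\[
\lim_{i\to\infty}\vol B(o_i,t)=\omega_nt^n\quad\text{for every }t>0.
\]
\end{thm}

The proof of Theorem \ref{main} has four steps.

\medskip\noindent{\bf Step 1.}
We construct approximate coordinates $F_i:M_i\to V$. On average, the image of a short geodesic is hardly longer than its chord. Hence its velocity makes a small angle with the chord. It follows that $V$ is Euclidean and that $dF_i$ is close to an isometry at most points. See Section 4.

\medskip\noindent{\bf Step 2.}
Step 1 does not yet bound the volume, because $F_i$ might cover $\R^n$ by several sheets whose orientations cancel. We show that if the angles are small on average and the distortion is at most a fixed $\delta(n)$, then the distortion is in fact almost zero. In a limit, each sheet carries a positive weight, and the contractibility of balls forces this weight to be an integer multiple of the total weight. So there is only one sheet. See Section 5.

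\medskip\noindent{\bf Step 3.}
Around most points the angles are small on average at every scale. Descending through dyadic scales with Step 2, we find that $F_i$ is almost distance preserving on the set of these points. This gives Theorem \ref{local}. See Sections 6 and 7.

\medskip\noindent{\bf Step 4.}
For rescalings of a fixed manifold, Theorem \ref{local} says that large balls have asymptotically Euclidean volume. The equality case of a monotonicity formula then gives flatness. See Section 8 and the Appendix.

\section{Some basic properties of admissible sequences}

\begin{lem}\label{ahl}
If \eqref{adm} holds, there is $K_1=K_1(n,K)$ such that
\begin{equation}\label{reg}
K_1^{-1}r^n\le\vol B(x,r)\le K_1r^n\quad\text{for all }x\in M_i\text{ and }0<r\le R_i.
\end{equation}
\end{lem}

\begin{proof}
Croke \cite[Proposition 14]{Cr80} proved that $\vol B(x,r)\ge c(n)r^n$ for $r\le\frac12\inj$. The upper bound is Lemma \ref{A2}.
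\end{proof}

By Gromov's precompactness theorem, every pointed admissible sequence has a subsequence converging in the pointed measured sense to some $(X,x,\mu)$. The space $X$ is proper, and $\mu$ satisfies \eqref{reg} for all $r>0$. We always realize such a convergence inside one ambient metric space.

The next lemma is the usual coning construction.

\begin{lem}\label{cone}
Let $Y$ be a compact metric space in which every ball is covered by $N$ balls of half the radius. There is $C=C(N)$ with the following property. Let $M$ be complete, $0<C\eps<\inj(M)$, and let $f:Y\to M$ be any map with $d(f(y),f(y'))\le d(y,y')+\eps$. Then there is a continuous $\tilde f:Y\to M$ with $d(f,\tilde f)\le C\eps$.
\end{lem}

\begin{proof}
Take a maximal $\eps$-separated set $y_1,\dots,y_m$ and a partition of unity subordinate to the balls $B(y_j,2\eps)$. At most $N^3$ of these balls meet at any point. Map their nerve to $M$ as follows. The vertex $j$ goes to $f(y_j)$. A simplex $j_0<\dots<j_k$ is mapped by joining $f(y_{j_k})$ to the image of the opposite face along minimizing geodesics.

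If the images of the vertices lie within $3\eps$ of a point, then by induction the image of the simplex lies within $3\cdot2^k\eps$ of it. So for $C=3\cdot2^{N^3+1}$ all geodesics used are unique and depend continuously on their endpoints. Compose this map with the map from $Y$ to the nerve given by the partition of unity.
\end{proof}

Finally, all norms on the space of quadratic forms on $\R^n$ are equivalent. Hence every linear map $A:\R^n\to\R^n$ satisfies, in the operator norm,
\begin{equation}\label{quad}
|AA^*-I|=|A^*A-I|\le C(n)\int_{\mathbb S^{n-1}}\big||Av|^2-1\big|\,dv.
\end{equation}

\section{An average estimate for the angle of geodesics}

\begin{lem}\label{angle}
Under the assumptions of Theorem \ref{local}, $V$ is isometric to $\R^n$. Moreover, there are positive numbers $\eps_i\to0$ and $\sqrt n$-Lipschitz maps $F_i:M_i\to\R^n$, with $F_i(o_i)=0$, such that the following hold for large $i$.
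\begin{enumerate}
\item[(i)] We have $\big|d(x,y)-|F_i(x)-F_i(y)|\big|\le\eps_i$ on $B(o_i,1/\eps_i)$, and the image of this ball is $\eps_i$-dense in $B(0,1/(2\eps_i))$.
\item[(ii)] We have $|\det dF_i|\le1$ almost everywhere.
\item[(iii)] For each fixed $R\ge1$ there are continuous maps $W_i:SM_i\to\R^n$ such that $|W_i|\le\sqrt n$, $|W_i\circ\varphi_t-W_i|\le2\sqrt n\,|t|/\sqrt{\eps_i}$, and
\begin{equation}\label{defect}
\int_{SB(o_i,R)}\Big(|dF_i-W_i|^2+(|W_i|-1)^2\Big)\,d\lambda\le C(n,K,R)\sqrt{\eps_i}.
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
Let $\|\cdot\|$ be the norm of $V$ and $k=\dim V$. Counting disjoint small balls with \eqref{reg} gives $k\le n$.

\medskip\noindent{\it Step 1. Coordinates.}
John's theorem \cite{Ba} provides a Euclidean norm $|\cdot|\ge\|\cdot\|$ on $V$, finitely many vectors $u_j$ with $|u_j|=1$, and numbers $c_j>0$, such that
\[
|\langle u_j,z\rangle|\le\|z\|,\qquad\sum_jc_j\langle u_j,z\rangle u_j=z\quad(z\in V),\qquad\sum_jc_j=k.
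\]
Let $\pi_i:B(o_i,1/\eta_i)\to V$ be pointed Gromov--Hausdorff approximations with error $\eta_i\to0$. The functions
\[
f_{ij}(x)=\inf\{\langle u_j,\pi_i(y)\rangle+d(x,y):y\in B(o_i,1/\eta_i)\}
\]
are $1$-Lipschitz on $M_i$ and lie within $\eta_i$ of $\langle u_j,\pi_i\rangle$ on $B(o_i,1/\eta_i)$. Put $F_i=\sum_jc_j(f_{ij}-f_{ij}(o_i))u_j$. Then $|F_i-\pi_i|\le2k\eta_i$ on this ball. Hence (i) holds for the norm $\|\cdot\|$, with $\eps_i$ a constant multiple of $\eta_i$.

By the Cauchy--Schwarz inequality, $|\sum_jc_jt_ju_j|^2\le\sum_jc_jt_j^2$ for all real $t_j$. Thus $F_i$ is $\sqrt k$-Lipschitz. Since the mean of $df_{ij}(v)^2$ over a fibre is $|\nabla f_{ij}|^2/n$, we also get
\begin{equation}\label{mean}
\int_{S_xM_i}|dF_i(v)|^2\,dv\le\frac kn\le1\quad\text{for almost every }x.
\end{equation}

\medskip\noindent{\it Step 2. Length and angle.}
Drop the index $i$ and put $\ell=\sqrt\eps$. Define the chord vectors
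\[
W^0(v)=\frac{F(\gamma_v(\ell))-F(\gamma_v(0))}\ell,\qquad W^s=W^0\circ\varphi_{-s}\quad(0\le s\le\ell).
\]
Each $W^s$ satisfies the two pointwise bounds in (iii). Geodesics of length $\ell$ are minimizing, so on $SB(o,R+3)$
\begin{equation}\label{chord}
\big|\|W^0\|-1\big|\le\ell,\quad\text{and hence}\quad|W^0|^2-1\ge-2\ell.
\end{equation}
The vector $W^0(v)$ is the mean velocity of $F\circ\gamma_v$ on $[0,\ell]$. Therefore, for almost every $v$,
\begin{equation}\label{excess}
\frac1\ell\int_0^\ell|dF(\varphi_sv)-W^0(v)|^2\,ds=\frac1\ell\int_0^\ell|dF(\varphi_sv)|^2\,ds-|W^0(v)|^2.
\end{equation}
This is the form of the length--angle estimate that we need: the deviation from the chord is paid for by the excess on the right.

Let $\chi:M\to[0,1]$ be $1$-Lipschitz, equal to $1$ on $B(o,R+1)$ and to $0$ outside $B(o,R+2)$. Integrate \eqref{excess} against $\chi\,d\lambda$ and use the invariance of $\lambda$. Replacing $\chi\circ\varphi_{-s}$ by $\chi$ costs at most $C\ell$, by \eqref{reg}. Together with \eqref{mean} this gives
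\[
\frac1\ell\int_0^\ell\!\!\int\chi|dF-W^s|^2\,d\lambda\,ds+\int\chi\big(|W^0|^2-1\big)\,d\lambda+\Big(1-\frac kn\Big)\int\chi\,d\lambda\le C\ell.
\]
By \eqref{chord}, the second term is at least $-C\ell$. Since $\int\chi\,d\lambda\ge K_1^{-1}$ and $\ell\to0$, we conclude that $k=n$. Now (ii) follows from \eqref{mean} and the inequality between arithmetic and geometric means.

The same display and \eqref{chord} show that $\int\chi\big||W^0|^2-1\big|\,d\lambda\le C\ell$, and that $\int\chi|dF-W^s|^2\,d\lambda\le C\ell$ for some $s\in[0,\ell]$. Take $W=W^s$. Since $(|W|-1)^2\le\big||W|^2-1\big|$, we obtain \eqref{defect}.

\medskip\noindent{\it Step 3. The norm is Euclidean.}
By \eqref{defect} and \eqref{chord}, both $|dF_i|-1$ and $\|dF_i\|-1$ tend to $0$ in $L^1(SB(o_i,1))$. Hence there are points $x_i$ at which their integrals over the fibre, in absolute value, tend to $0$. In orthonormal frames, a subsequence of the differentials at $x_i$ converges to a linear map $A:\R^n\to V$ with $|Av|=\|Av\|=1$ for all unit vectors $v$. As $\dim V=n$, the two norms coincide.
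\end{proof}

\section{A key topological observation}

The following self-improvement of the distortion is the main step of the paper.

\begin{lem}\label{key}
There is $\delta=\delta(n)\in(0,\frac14]$ with the following property. Let $M_i$ be admissible and $x_i\in M_i$. Let $F_i:M_i\to\R^n$ be $\sqrt n$-Lipschitz with $F_i(x_i)=0$. Let $W_i:SM_i\to\R^n$ be continuous, with $|W_i|\le\sqrt n$ and $|W_i\circ\varphi_t-W_i|\le\beta_i|t|$, where $\beta_i\to0$. Suppose that for each $R\ge1$
\begin{gather}
\int_{SB(x_i,R)}\Big(|dF_i-W_i|^2+(|W_i|-1)^2\Big)\,d\lambda\to0,\label{h1}\\
D_i(x_i,R)\le\delta\quad\text{for all large }i.\label{h2}
\end{gather}
Then $D_i(x_i,1)\to0$.
\end{lem}

Passing to a subsequence, we may assume that $(M_i,x_i,\vol)\to(X,x,\mu)$ and that $F_i$ converges to a $\sqrt n$-Lipschitz map $F:X\to\R^n$. It suffices to prove that $F$ preserves distances. Write $|y|=d(x,y)$. By \eqref{h2},
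\begin{equation}\label{coarse}
\big|d(y,y')-|F(y)-F(y')|\big|\le\delta\max\{1,|y|,|y'|\}.
\end{equation}
In particular, $F$ is proper. By \eqref{h1} and \eqref{quad}, for each $R$,
\begin{equation}\label{iso}
\int_{B(x_i,R)}|dF_i\,dF_i^*-I|\,d\vol\to0.
\end{equation}
We first establish two properties of $F$.

\begin{lem}\label{lift}
For every $y\in X$ and every unit vector $w\in\R^n$, there is an isometric embedding $\gamma:\R\to X$ with $\gamma(0)=y$ and $F(\gamma(t))=F(y)+tw$.
\end{lem}

\begin{proof}
Choose $y_i\in M_i$ converging to $y$, and fix $\eta,T>0$. By \eqref{iso} and \eqref{reg}, the sets
\[
E_i=\{v\in SB(y_i,\eta):|dF_i(v)-w|<\eta\}
\]
satisfy $\liminf\lambda(E_i)>0$. On the other hand,
\[
|dF_i\circ\varphi_t-dF_i|\le|dF_i-W_i|\circ\varphi_t+|dF_i-W_i|+\beta_i|t|.
\]
So \eqref{h1} gives
\[
\int_{E_i}\int_{-T}^T|dF_i(\varphi_tv)-dF_i(v)|\,dt\,d\lambda\to0.
\]
Hence there are $v_i\in E_i$ with
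\[
|F_i(\gamma_{v_i}(t))-F_i(\gamma_{v_i}(0))-tw|\le\eta T+o(1)\quad\text{for }|t|\le T.
\]
These geodesic segments are minimizing for large $i$. Let $i\to\infty$, then $\eta\to0$, and then $T\to\infty$, using the Arzel\`a--Ascoli theorem each time.
\end{proof}

In particular, $F$ is onto, and
\begin{equation}\label{near}
d(y,F^{-1}(z))\le|F(y)-z|\quad\text{for all }y\in X,\ z\in\R^n.
\end{equation}

\begin{lem}\label{weight}
The fibres of $F$ are finite. There is a function $\theta:X\to(0,\infty)$ with the following property. If $B\subset\R^n$ is an open ball and $O$ is open and closed in $F^{-1}(B)$, then
\[
\theta(O):=\sum_{y\in O\cap F^{-1}(z)}\theta(y)
\]
does not depend on $z\in B$. In particular, all fibres have the same total weight $\Theta$.
\end{lem}

\begin{proof}
We claim that $F_*(\mu|_O)$ is a constant multiple of Lebesgue measure on $B$. Let $\zeta\in C_c^\infty(B)$. The compact set $F^{-1}(\supp\zeta)$ is the disjoint union of its part in $O$ and its part outside $O$, and both parts are compact. Choose a Lipschitz function $\chi$ with bounded support on the ambient space, equal to $1$ near the first part and to $0$ near the second. Put $f_i=\chi\cdot(\zeta\circ F_i)$ on $M_i$. For large $i$,
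\[
df_i=\chi\,\langle\nabla\zeta\circ F_i,dF_i\rangle\quad\text{almost everywhere}.
\]

By invariance of $\lambda$,
\[
\int_0^1\!\!\int df_i\,(W_i\circ\varphi_{-t})\,d\lambda\,dt
=\int(f_i\circ\varphi_1-f_i)W_i\,d\lambda
=\int f_i\,(W_i\circ\varphi_{-1}-W_i)\,d\lambda\to0.
\]
On the left we may replace $W_i\circ\varphi_{-t}$ by $W_i$, and then by $dF_i$, with error $o(1)$. Integrating over the fibres, we find
\[
\frac1n\int\chi\;dF_i\,dF_i^*(\nabla\zeta\circ F_i)\,d\vol\to0.
\]
By \eqref{iso}, this means $\int_O\nabla\zeta\circ F\,d\mu=0$. So $F_*(\mu|_O)$ has zero distributional gradient, which proves the claim. Denote its density by $c(O)$.

Taking $O=F^{-1}(B)$ for all $B$, we see that $F_*\mu$ is a constant $\Theta$ times Lebesgue measure. If $F^{-1}(z)$ contains $m$ distinct points, the balls of small radius $\rho$ about them are disjoint and lie in $F^{-1}(B(z,\sqrt n\rho))$. Thus $mK_1^{-1}\le\Theta\omega_nn^{n/2}$, and the fibres are finite.

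By \eqref{near}, for small $\rho$ the set $F^{-1}(B(z,\rho))$ is the disjoint union of the open sets
\[
O_y=B(y,\rho)\cap F^{-1}(B(z,\rho)),\qquad y\in F^{-1}(z).
\]
Set $\theta(y)=c(O_y)$. This does not depend on the small number $\rho$, and it is positive because $\mu$ has full support. If $O$ is as in the statement and $z\in B$, then for small $\rho$ each $O_y$ lies in $O$ or is disjoint from it. Therefore $\sum_{y\in O\cap F^{-1}(z)}\theta(y)=c(O)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{key}]
By Lemma \ref{lift}, $F$ preserves distances as soon as it is injective. So we fix $y_0\in X$, put $z_0=F(y_0)$, and show that $\theta(y_0)=\Theta$.

\medskip\noindent{\it Step 1. A trace map.}
We use sheaf cohomology with real coefficients \cite{Br}. Since $F$ is proper with finite fibres, the higher direct images of the constant sheaf vanish. Hence, for open $G\subset\R^n$,
\[
H_c^n(F^{-1}(G);\R)=H_c^n(G;F_*\R).
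\]
This identification commutes with extension by zero, and under it $F^*$ is induced by the natural morphism $\R\to F_*\R$.

If $f$ is locally constant on $F^{-1}(G)$, then $z\mapsto\sum_{y\in F^{-1}(z)}\theta(y)f(y)$ is locally constant on $G$, by Lemma \ref{weight}. This defines a morphism of sheaves $F_*\R\to\R$. It induces maps
\[
\tau:H_c^n(F^{-1}(G))\to H_c^n(G)
\]
that commute with extension by zero. Let $B$ and $O$ be as in Lemma \ref{weight}, and let $[B]\in H_c^n(B)$ be the orientation class. The composite $1\mapsto\mathbf 1_O\mapsto\theta(O)$ is multiplication by $\theta(O)$, so
\begin{equation}\label{trace}
\tau\big((F|_O)^*[B]\big)=\theta(O)\,[B].
\end{equation}

\medskip\noindent{\it Step 2. A map that detects the sheet of $y_0$.}
Choose $\rho>0$ so that the other points of $F^{-1}(z_0)$ are at distance more than $5\rho$ from $y_0$. By \eqref{near},
\begin{equation}\label{annulus}
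|F(y)-z_0|\ge\rho\quad\text{whenever }\rho\le d(y,y_0)\le4\rho.
\end{equation}
Let $B=B(z_0,\rho/2)$ and $O=F^{-1}(B)\cap B(y_0,\rho)$. Identify $\mathbb S^n$ with $B\cup\{\infty\}$, and let $q:\R^n\to\mathbb S^n$ collapse the complement of $B$ to $\infty$.

Define $\psi:X\to\mathbb S^n$ to be $q\circ F$ on $B(y_0,2\rho)$ and $\infty$ elsewhere. Define $\psi_i:M_i\to\mathbb S^n$ in the same way, using $F_i$ and points of $M_i$ converging to $y_0$. By \eqref{annulus}, $\psi$ is continuous, and so is $\psi_i$ for large $i$.

Fix $R\ge1$ with $R/4>|y_0|+3\rho$ and $B\subset G:=B(0,R)$. Put
\[
Y=F^{-1}(\overline G),\qquad Y_0=F^{-1}(\partial G).
\]
These sets are compact, and $H^n(Y,Y_0)=H_c^n(F^{-1}(G))$. By \eqref{coarse}, we have $|y|\le2R$ on $Y$ and $|y|\ge R/2$ on $Y_0$. The map $\psi$ sends $Y_0$ to $\infty$. The class $\psi^*[\mathbb S^n]\in H^n(Y,Y_0)$ is the extension by zero of $(F|_O)^*[B]$. Thus \eqref{trace} gives
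\begin{equation}\label{first}
\tau(\psi^*[\mathbb S^n])=\theta(y_0)\,[G].
\end{equation}

\medskip\noindent{\it Step 3. Up to homotopy, $\psi$ factors through $F$.}
The space $Y$ is doubling. So Lemma \ref{cone} gives continuous maps $u_i:Y\to M_i$ with $\sup_yd(u_i(y),y)\to0$. Then $\psi_i\circ u_i\to\psi$ uniformly. For large $i$, these two maps are therefore homotopic as maps $(Y,Y_0)\to(\mathbb S^n,\infty)$.

For $z\in\overline G$, Lemma \ref{lift} gives a point $\sigma(z)\in F^{-1}(z)$ with $|\sigma(z)|=|z|$. By \eqref{coarse},
\[
d(\sigma(z),\sigma(z'))\le|z-z'|+\delta R.
\]
Move $\sigma$ to $M_i$ and apply Lemma \ref{cone} with $\eps=2\delta R$. For large $i$ we obtain a continuous map $s_i:\overline G\to M_i$ with $d(s_i,\sigma)\le C_0\delta R$, where $C_0$ depends only on $n$. We now fix
\[
\delta=\frac1{8(C_0+3)}.
\]

For $y\in Y$, \eqref{coarse} gives $d(y,\sigma(F(y)))\le2\delta R$. Hence
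\[
d\big(u_i(y),s_i(F(y))\big)\le(C_0+3)\delta R=R/8.
\]
For large $i$, the unique minimizing geodesics between these points form a homotopy from $u_i$ to $s_i\circ F$. When $y\in Y_0$, the geodesic stays outside $B(x_i,R/4)$, and there $\psi_i=\infty$. Consequently, $\psi$ is homotopic to $(\psi_i\circ s_i)\circ F$ as a map of pairs.

Let $m\in\mathbb Z$ be the degree of $\psi_i\circ s_i:(\overline G,\partial G)\to(\mathbb S^n,\infty)$. Then $\psi^*[\mathbb S^n]=m\,F^*[G]$. Applying $\tau$, and using \eqref{trace} and \eqref{first}, we get
\[
\theta(y_0)=m\,\Theta.
\]
Since $0<\theta(y_0)\le\Theta$, it follows that $\theta(y_0)=\Theta$. All weights are positive, so $F^{-1}(z_0)=\{y_0\}$.
\end{proof}

\section{Estimates of the distortion at all small scales}

Keep the assumptions of Theorem \ref{local} and fix $R\ge1$. Let $F_i$, $\eps_i$ and $W_i$ be given by Lemma \ref{angle}, with $R+1$ in place of $R$. Set
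\[
e_i(x)=\int_{S_xM_i}\Big(|dF_i-W_i|^2+(|W_i|-1)^2\Big)\,dv,
\]
and define the set of good points
\[
\cA_i=\Big\{x\in B(o_i,R):\int_{B(x,r)}e_i\,d\vol\le\eps_i^{1/4}r^n\ \text{ for all }0<r\le1\Big\}.
\]

\begin{lem}\label{descent}
We have $\vol(B(o_i,R)\setminus\cA_i)\to0$. Moreover, for each $\eta\in(0,\delta/2]$ and all large $i$,
\begin{equation}\label{dyadic}
D_i(x,2^{-j})\le\eta\quad\text{for all }x\in\cA_i\text{ and all integers }j\ge0.
\end{equation}
\end{lem}

\begin{proof}
Each point of $B(o_i,R)\setminus\cA_i$ is the centre of a ball on which the defining inequality fails. By the Vitali covering lemma, there are disjoint such balls whose fivefold enlargements cover this set. Thus \eqref{reg} and \eqref{defect} give
\[
\vol(B(o_i,R)\setminus\cA_i)\le5^nK_1\eps_i^{-1/4}\int_{B(o_i,R+1)}e_i\,d\vol\le C\eps_i^{1/4}.
\]

Suppose that \eqref{dyadic} fails along a subsequence, at points $x_i\in\cA_i$. Descend from $j=0$, and let $r_i=2^{-j_i}$ be the first scale at which it fails. Lemma \ref{angle}(i) gives $D_i(x_i,r)\le\eps_i/r$ for $r\le1$, so
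\begin{equation}\label{tiny}
r_i<\eps_i/\eta.
\end{equation}
For $r_i\le r\le\frac12$, there is a dyadic number in $(r,2r]$, and \eqref{dyadic} holds at that scale. Hence $D_i(x_i,r)\le2\eta\le\delta$.

Divide the distance of $M_i$ by $r_i$, replace $F_i$ by $(F_i-F_i(x_i))/r_i$, and keep $W_i$. The new sequence is admissible, and we have just verified \eqref{h2}. Condition \eqref{h1} follows from $x_i\in\cA_i$. By Lemma \ref{angle}(iii) and \eqref{tiny}, we may take
\[
\beta_i=\frac{2\sqrt n\,r_i}{\sqrt{\eps_i}}\le\frac{2\sqrt{n\eps_i}}\eta\to0.
\]
Lemma \ref{key} now gives $D_i(x_i,r_i)\to0$ in the original scale. This contradicts $D_i(x_i,r_i)>\eta$.
\end{proof}

\section{Convergence of the volumes of balls}

\begin{proof}[Proof of Theorem \ref{local}]
Lemma \ref{angle} shows that $V=\R^n$. Fix $t>0$ and $R\ge\max\{1,t\}$.

\medskip\noindent{\it Step 1. Upper bound.}
Let $\eta\in(0,\delta/2]$, and let $x,y\in\cA_i$ be distinct. If $d(x,y)<1$, apply \eqref{dyadic} with $2^{-j-1}\le d(x,y)<2^{-j}$. Otherwise apply Lemma \ref{angle}(i). For large $i$, both cases give
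\[
|F_i(x)-F_i(y)|\ge(1-2\eta)\,d(x,y).
\]
So $F_i$ is injective on $\cA_i$, and its inverse is $(1-2\eta)^{-1}$-Lipschitz. Since $F_i(B(o_i,t))\subset B(0,t+\eps_i)$,
\[
\vol(\cA_i\cap B(o_i,t))\le(1-2\eta)^{-n}\omega_n(t+\eps_i)^n.
\]
The rest of $B(o_i,t)$ has volume $o(1)$ by Lemma \ref{descent}. Letting $\eta\to0$, we obtain $\limsup\vol B(o_i,t)\le\omega_nt^n$.

\medskip\noindent{\it Step 2. Lower bound.}
Let $0<t'<t''<t$. By Lemma \ref{angle}(i) and Lemma \ref{cone}, for large $i$ there is a continuous map
\[
s_i:\overline{B(0,t'')}\to B(o_i,t)\quad\text{with}\quad|F_i(s_i(z))-z|\le C\eps_i.
\]
By degree theory, the image of $F_i\circ s_i$ contains $B(0,t')$ for large $i$. Hence so does $F_i(B(o_i,t))$. The area formula and Lemma \ref{angle}(ii) give $\vol B(o_i,t)\ge\omega_n(t')^n$. Let $t'\to t$.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{closed}}

\begin{proof}[Proof of Theorem \ref{main}]
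We have $\inj(M)=\infty$. By \eqref{growth}, there are $K$ and $T_j\to\infty$ with $\vol B(o,2T_j)\le KT_j^n$. For each $x\in M$ and large $j$, we have $B(x,T_j)\subset B(o,2T_j)$. So Lemma \ref{A2} gives
\[
\vol B(x,r)\le C(n,K)r^n\quad\text{for all }x\in M,\ r>0.
\]
Thus any sequence of rescalings of $M$ is admissible.

Choose $r_i\to\infty$ such that $(M,d/r_i,o)$ converges to a normed space. By Theorem \ref{local}, $r_i^{-n}\vol B(o,tr_i)\to\omega_nt^n$ for all $t>0$. Lemma \ref{A3} shows that $M$ is isometric to $\R^n$.
\end{proof}

For Theorem \ref{closed} we use two published results.

\begin{enumerate}
\item[(SW)] Sormani--Wenger \cite{SW}. Consider closed connected oriented Riemannian $n$-manifolds with uniformly bounded volumes and diameters. Suppose there are $r_0$ and $\Lambda$ such that every ball of radius $r\le r_0$ is contractible in the concentric ball of radius $\Lambda r$. Then every Gromov--Hausdorff limit of these manifolds is countably $\cH^n$-rectifiable.
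\item[(K)] Kirchheim \cite[Theorem 9]{Ki}. Let $X$ be countably $\cH^n$-rectifiable with $\cH^n(X)<\infty$. Then at almost every $x$ we have $\cH^n(B(x,r))/(\omega_nr^n)\to1$ as $r\to0$. Moreover, there are a closed set $A\ni x$ of density one at $x$ and a map from $A$ to an $n$-dimensional normed space $V_x$, whose bi-Lipschitz constant on $A\cap B(x,r)$ tends to $1$ as $r\to0$.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{closed}]
\noindent{\it Step 1.}
As in Lemma \ref{ahl}, the bounds \eqref{reg} hold for $r\le\iota/3$, with a constant depending on $n,\iota,v$. Let $\mu$ be a weak limit of the volume measures along a subsequence. It satisfies the same bounds, so it is comparable to $\cH^n$ on $X$. For (i) it suffices to show that $\mu=\cH^n$.

Balls of radius less than $\iota$ in $M_i$ are contractible. Apply (SW) to the $M_i$, replacing the nonorientable ones by their orientable double covers. The space $X$ is a $1$-Lipschitz image of the resulting limit, so it is countably $\cH^n$-rectifiable.

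\medskip\noindent{\it Step 2.}
Let $x$ be a point as in (K). Since balls of radius $r$ in $X$ have measure at least $cr^n$, the set $A$ is $o(r)$-dense in $B(x,r)$. A ball of radius $r$ in $V_x$ has Hausdorff measure $\omega_nr^n$, so the image of $A\cap B(x,r)$ is $o(r)$-dense in such a ball. Hence $(X,d/r,x)\to(V_x,0)$ as $r\to0$.

\medskip\noindent{\it Step 3.}
Take $r_j\to0$ with $\mu(\partial B(x,r_j))=0$, and points $x_i\in M_i$ converging to $x$. If $i_j$ increases fast enough, then $(M_{i_j},d/r_j,x_{i_j})\to(V_x,0)$ and
\[
r_j^{-n}\big|\vol B(x_{i_j},r_j)-\mu(B(x,r_j))\big|\to0.
\]
This sequence is admissible, with $R_j=\iota/(3r_j)$. By Theorem \ref{local}, $V_x$ is Euclidean, which proves (ii). The same theorem gives $\mu(B(x,r_j))/(\omega_nr_j^n)\to1$. By (K) and the Lebesgue differentiation theorem in doubling spaces, $d\mu/d\cH^n=1$ almost everywhere. This proves (i).
\end{proof}

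\begin{proof}[Proof of Corollary \ref{cor}]
The metric $g$ is complete and satisfies \eqref{growth}, and $(\R^n,\|\cdot\|)$ is one of its asymptotic cones. So (i) follows from Theorem \ref{main}.

In (ii), the trajectories of energy $h$ are the geodesics of $g$, up to parametrization. Hence $g$ has no conjugate points and is flat by (i). An isometry from $(\R^n,g)$ to $(\R^n,g_0)$ is a conformal diffeomorphism of $\R^n$, and therefore a similarity. Thus $h+U$ is constant.
\end{proof}

\appendix
\section{Auxiliary facts on the volumes of balls}

We prove here the two facts about a single manifold that were used above, Lemmas \ref{A2} and \ref{A3}. The second is covered by \cite{BE} for surfaces and by \cite{Cr92} for universal covers of closed manifolds.

Let $M$ be complete, $o\in M$ and $0<2T<\inj(M)$. Put $r=d(o,\cdot)$, and write the area of the sphere $\{r=s\}$ as $n\omega_na(s)^{n-1}$. Then $a$ is smooth and positive on $(0,T]$, and $a(s)/s\to1$ as $s\to0$. For $u>0$ define
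\begin{align*}
\Phi(u)&=(n-1)\int_0^{\min\{1,u\}}t^{n-2}(1-t^2/u^2)^{-1/2}\,dt,\\
L(u)&=(n-1)\int_0^1t^{n-2}\Big(1-\sqrt{(1-t^2/u^2)_+}\Big)\,dt.
\end{align*}
Direct differentiation gives $(uL)'=1-\Phi$ and
\[
-L'(u)=(n-1)u^{-3}\int_0^{\min\{1,u\}}t^n(1-t^2/u^2)^{-1/2}\,dt.
\]
Thus $L$ is decreasing, with $0<L\le1$. The function $-u^{2-n}L'(u)$ is constant on $(0,1]$ and decreasing on $[1,\infty)$, so $L$ is a convex function of $u^{n-1}$. Since $y/2\le1-\sqrt{1-y}\le y$ on $[0,1]$, we also have
\begin{equation}\label{Ldecay}
L(\Lambda u)\le2\Lambda^{-2}L(u)\quad\text{for }u,\Lambda\ge1.
\end{equation}
In particular, $c_*=\int_0^\infty L(u)\,du$ is finite.

For $p>0$ put
\[
H_T(p)=\frac1p\int_0^TL\Big(\frac{a(s)}p\Big)ds,\qquad
\Delta_T(p)=\int_0^T\Big(1-\Phi\Big(\frac{a(s)}p\Big)\Big)ds.
\]
Then $H_T'(p)=-\Delta_T(p)/p^2$. The substitution $s=pt$ and dominated convergence give $H_T(0+)=c_*$. Hence
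\begin{equation}\label{mono}
H_T(p)=c_*-\int_0^p\Delta_T(p')\,\frac{dp'}{(p')^2}.
\end{equation}

Every geodesic segment in $\overline{B(o,T)}$ has length at most $2T$. Otherwise it would contain a minimizing segment longer than $2T$, which is impossible. A \emph{chord} is an orbit of $\varphi_t$ that starts transversally at $\{r=T\}$ and ends at its first return to this sphere. Santal\'o's formula (see \cite{Cr80}) states that on $SB(o,T)$ we have $d\lambda=d\nu\,dt$, where $\nu$ is a finite nonatomic measure on the set of chords and $t$ is arc length.

Write also $\lambda=\int_0^T\lambda_s\,ds$, where $\lambda_s$ lives on the unit vectors based on $\{r=s\}$. Define
\[
J(v)=a(r)\sqrt{1-dr(v)^2},\qquad C_p=\{J\le p\},\qquad m=\omega_{n-1}p^{n-1}.
\]
Thus $C_p=\{|dr|\ge\kappa\}$, where $\kappa=\sqrt{(1-p^2/a(r)^2)_+}$. Integration over spherical caps gives
\begin{equation}\label{caps}
\lambda_s(C_p)=2m\,\Phi(a(s)/p),\qquad
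\int_{C_p}|dr|\,d\lambda_s=2\omega_{n-1}\min\{a(s),p\}^{n-1}.
\end{equation}

Suppose that $E$ is the union of a family $\Gamma$ of chords, all of which meet $\{r\le b\}$. Each of them crosses every level $s\in(b,T)$ at least twice. Applying Santal\'o's formula to $\mathbf 1_E\,\chi(r)|dr|$, for arbitrary $\chi\ge0$ supported in $(b,T)$, we get
\begin{equation}\label{flux}
2\nu(\Gamma)\le\int_E|dr|\,d\lambda_s\le2\omega_{n-1}a(s)^{n-1}\quad\text{for almost every }s\in(b,T).
\end{equation}

\begin{lem}\label{A1}
For every $p>0$ there is a measurable union of chords $E$ such that
\[
\int_{(E\triangle C_p)\cap SB(o,T)}\big||dr|-\kappa\big|\,d\lambda\le2m\,\Delta_T(p).
\]
In particular, $\Delta_T\ge0$. Hence $H_T$ is nonincreasing and at most $c_*$.
\end{lem}

\begin{proof}
Call the minimum of $r$ on a chord its depth. Since $\nu$ is nonatomic, we can choose $b\in[0,T]$ and a family $\Gamma$ with
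\[
\{\text{depth}<b\}\subset\Gamma\subset\{\text{depth}\le b\},
\]
such that $\nu(\Gamma)\le m$, with equality if $b<T$. Let $E$ be the union of $\Gamma$. Then $\lambda(E)\le2Tm$. We claim that for almost every $s\in(0,T)$,
\begin{equation}\label{level}
\int_{E\triangle C_p}\big||dr|-\kappa\big|\,d\lambda_s\le\lambda_s(E)-\lambda_s(C_p).
\end{equation}

If $s<b$, then $E$ has full $\lambda_s$-measure, and \eqref{level} holds because the integrand is at most $1$. If $s>b$, then \eqref{flux} and \eqref{caps} give $\int_E|dr|\,d\lambda_s\ge2m\ge\int_{C_p}|dr|\,d\lambda_s$. Therefore
\[
\int_{E\triangle C_p}\big||dr|-\kappa\big|\,d\lambda_s
=\int(\mathbf 1_E-\mathbf 1_{C_p})(\kappa-|dr|)\,d\lambda_s
\le\kappa\big(\lambda_s(E)-\lambda_s(C_p)\big).
\]
When $0<\kappa\le1$, this implies \eqref{level}. When $\kappa=0$, it shows that $E\triangle C_p$ is null, and both sides of \eqref{level} vanish.

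Integrate \eqref{level} over $s$ and use \eqref{caps}.
\end{proof}

\begin{lem}\label{A2}
If $2T<\inj(M)$ and $\vol B(o,T)\le KT^n$, then $\vol B(o,s)\le C(n,K)s^n$ for all $0<s\le T$.
\end{lem}

\begin{proof}
We may assume $s\le T/2$. Let $\alpha=\min_{[s,T]}a$. Chords are minimizing, so each spends time at most $2s$ in $B(o,s)$. Applying \eqref{flux} to the chords that meet this ball gives
\begin{equation}\label{alpha}
\vol B(o,s)\le2s\,\omega_{n-1}\alpha^{n-1}.
\end{equation}

By Markov's inequality, there is $K_2=K_2(n,K)$ such that $a\le K_2T$ on a subset of $[0,T]$ of measure greater than $T/2$. Hence
\[
\alpha\le K_2T\quad\text{and}\quad H_T(K_2T)\ge c_1:=L(1)/(2K_2).
\]
For $\Lambda\ge1$, Lemma \ref{A1} gives $H_T(\alpha/\Lambda)\ge c_1$ and $H_T(\alpha)\le c_*$. Using \eqref{Ldecay} on $[s,T]$, we find
\[
\frac{c_1\alpha}\Lambda\le\int_0^TL\Big(\frac{\Lambda a}\alpha\Big)
\le s+\frac2{\Lambda^2}\int_s^TL\Big(\frac a\alpha\Big)
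\le s+\frac{2c_*\alpha}{\Lambda^2}.
\]
The choice $\Lambda=\max\{1,4c_*/c_1\}$ gives $\alpha\le2\Lambda s/c_1$. Insert this in \eqref{alpha}.
\end{proof}

\begin{lem}\label{A3}
Suppose that $\inj(M)=\infty$ and that, for some sequence $r_i\to\infty$, we have $r_i^{-n}\vol B(o,tr_i)\to\omega_nt^n$ for all $t>0$. Then $M$ is isometric to $\R^n$.
\end{lem}

\begin{proof}
\noindent{\it Step 1.}
As $T\to\infty$, $H_T$ increases to a nonincreasing function $H\le c_*$, and
\[
H(r_i)=\int_0^\infty L\big(a(tr_i)/r_i\big)\,dt.
\]
By hypothesis, the integral of $(a(tr_i)/r_i)^{n-1}$ over any bounded interval converges to that of $t^{n-1}$. Recall that $L(u)$ is convex in $u^{n-1}$. Jensen's inequality on the intervals of a fine partition gives $\liminf H(r_i)\ge c_*$. Hence $H\equiv c_*$. By \eqref{mono} and Fatou's lemma, for almost every $p$ there is a sequence $T_j\to\infty$ with $\Delta_{T_j}(p)\to0$.

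\medskip\noindent{\it Step 2.}
Fix such a $p$, and let $E_j$ be the set given by Lemma \ref{A1} for $T=T_j$. Since $|dr|\ne\kappa$ almost everywhere, $E_j\to C_p$ locally in measure. Each $E_j$ is invariant under the flow as long as the orbit stays in $B(o,T_j)$. Therefore $C_p$ is invariant under each $\varphi_t$, up to a null set. This holds for a dense set of $p$, and $J$ is continuous, so $J$ is constant along geodesics.

Differentiating $J^2$ along a geodesic gives $r'\big(a'(r)(1-(r')^2)-a(r)r''\big)=0$. By continuity,
\[
\Hess r=\frac{a'(r)}{a(r)}\,(g-dr^2)\quad\text{on }M\setminus\{o\}.
\]
By the Riccati equation, every tangent plane containing $\nabla r$ has sectional curvature $-a''(r)/a(r)$. Letting $r\to0$, we see that all planes at $o$ have the same curvature.

\medskip\noindent{\it Step 3.}
The hypothesis does not depend on the choice of $o$. So the sectional curvature is a function on $M$, and this function is constant on every distance sphere. Any two points lie on a sphere centred at their midpoint, so the curvature is constant. As $\inj(M)=\infty$, the manifold is Euclidean or hyperbolic space. The volume hypothesis excludes the second case.
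\end{proof}

\end{document}
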